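\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbb #1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title{Complete integrability of bi-Hamiltonian equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

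\begin{abstract}
\noindent
We prove a general theorem of Liouville completeness for pairs of compatible non-local Poisson structures $H,K$ on the space of smooth periodic fields. The solutions of the linear equation $(H+zK)\xi=0$ form a Lie algebra. Suppose that it is semisimple at one point, with inner monodromy, and that the pencil is elliptic and regular at $z=\infty$. Then the Floquet multipliers of this equation are complete at a generic field, up to a finite dimensional defect whose vanishing we characterize. For polynomial pencils with constant leading coefficients, and some others, the Lenard-Magri scheme alone gives the same system. In particular, the local Hamiltonians of the Drinfeld-Sokolov hierarchy of every simple Lie algebra are complete, and all smooth first integrals of this hierarchy are in involution.
\end{abstract}

\noindent
\emph{Keywords and phrases:} non-local Poisson structure, Lenard-Magri scheme, complete integrability, Kronecker pencil, Drinfeld-Sokolov hierarchy.

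\medskip
\noindent
\emph{Mathematics Subject Classification:} 37K10 (Primary); 37K30, 34L10, 17B80 (Secondary).

\tableofcontents

\section{Introduction}

Let $H$ and $K$ be compatible Poisson structures on the space of functions $u(x)=(u_1,\dots,u_\ell)$. The Lenard-Magri scheme \cite{Mag78} consists in solving the recursion
\begin{equation}\label{eq:LM}
K\xi_0=0\,,\qquad K\xi_{n+1}=H\xi_n=P_{n+1}\,.
\end{equation}
When it succeeds, the $\xi_n$ are gradients of functionals in involution, and the equations $u_{t_n}=P_n$ form a hierarchy. De Sole and Kac \cite{DSK13} put this scheme on a rigorous basis for non-local Poisson structures, that is, for ratios of matrix differential operators.

In infinitely many degrees of freedom, a sequence of integrals can be infinite and still be far too small. For this reason it is proposed in \cite[Def.\,7.11]{DSK13} to call a hierarchy \emph{completely integrable} if the span $\Xi$ of its gradients and the span $\Pi$ of its vector fields satisfy
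\begin{equation}\label{eq:complete}
\Xi^\perp=\Pi\,,\qquad \Pi^\perp=\Xi\,.
\end{equation}
In \cite{DSK13} the complements are taken among differential functions, and the study of the notion is left to future work. The model for it is the condition of Liouville. This is \eqref{eq:complete} at a point $u$ of the phase space, with closed spans, and with complements taken among \emph{all} smooth vectors and covectors at $u$. It says that the integrals cut out a Lagrangian subspace. Hence it leaves no room for a further independent integral in involution, local or not.

We prove completeness in this sense, on the space of smooth periodic fields, for a general class of pencils. We do not assume a Lax representation or any inverse spectral theory.

Our main object is the linear ordinary differential equation
\begin{equation}\label{eq:ode}
(H+zK)\xi=0\,,\qquad z\in\mb C\,,
\end{equation}
suitably interpreted in the non-local case. Its solutions on the line form a finite dimensional Lie algebra, and its monodromy $M(z,u)$ is an automorphism of this algebra (Proposition \ref{prop:lie}). We call the pencil \emph{semisimple} if, for a single pair $(z,u)$, this Lie algebra is semisimple, the monodromy is inner, and the corank of $K$ on the circle does not exceed the rank of the Lie algebra (Definition \ref{def:ss}). We also require the pencil to be \emph{elliptic} (Definition \ref{def:ell}). This means that $H$ has higher order than $K$ and that the leading coefficient of the recursion operator, the \emph{separant}, satisfies Agmon's condition. The last condition always holds if the separant is constant or has real spectrum. The word \emph{generic} refers to a residual set in the $C^\infty$ topology.

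\begin{theorem}\label{thm:main}
Consider a pencil of non-local Poisson structures which is elliptic and semisimple on a connected open set $\mc M$ of real or complex periodic fields. There is a finite set $Z\subset\mb C$ with the following properties.
\begin{enumerate}[(a)]
\item The functionals $\tr M(z,u)^n$, $z\notin Z$, $n\geq1$, are in involution with respect to $H$ and $K$. For generic $u\in\mc M$, the closed spans $\Xi$ and $\Pi$ of their gradients and of their Hamiltonian vector fields satisfy $\dim\Xi^\perp/\Pi<\infty$. They satisfy \eqref{eq:complete} if and only if the number of periodic solutions of \eqref{eq:ode} does not jump at any point of $Z$.
\item Suppose that the separant is constant and that the entire fields (Definition \ref{def:entire}) are dense in $\mc M$. Then, for generic $u$, the terms of the Lenard-Magri scheme span dense subspaces of $\Xi$ and $\Pi$.
\end{enumerate}
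\end{theorem}

The assumptions of (b) hold for all polynomial pencils with constant leading coefficients. For the Drinfeld-Sokolov pencils $Z$ is empty, and we obtain the following result. It covers the KdV, Boussinesq and all Gelfand-Dickey hierarchies.

\begin{theorem}\label{thm:DS}
Let $\mf g$ be a simple Lie algebra of rank $\ell$. The local Hamiltonians and flows of its principal Drinfeld-Sokolov hierarchy satisfy \eqref{eq:complete} at a generic point of $C^\infty(S^1,\mb R^\ell)$ and of $C^\infty(S^1,\mb C^\ell)$. Any two functionals with continuously varying smooth gradients, which are conserved by all flows of the hierarchy, are in involution everywhere with respect to both brackets.
\end{theorem}

The proof has three parts. The first is a criterion (Theorem \ref{thm:crit}): if the corank of an elliptic pencil does not jump at $z=\infty$, then completeness holds exactly when it does not jump at any finite $z$. We obtain it by combining Kalman's decomposition of a linear control system with the method of Keldysh and Agmon \cite{Ag62}. In the second part we show that $u\mapsto M(z,u)$ is a submersion to the adjoint group. Jumps occur at the irregular elements of this group, which have codimension three \cite{St65}, so a generic curve $z\mapsto M(z,u)$ misses them. The third part concerns the local integrals, which see only the asymptotic expansion at $z=\infty$. At entire fields an estimate of Ovsyannikov type shows that this expansion loses no information. A Baire category argument carries the conclusion over to generic smooth fields.

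Let us compare this with earlier work. In finite dimensions the criterion is due to Bolsinov \cite{Bol92}, and the Lie bracket on the kernel of a Poisson tensor is classical \cite{We83}; see \cite{BI14,Ko24} for later developments. The closest predecessor of our approach is the work of Gelfand and Zakharevich \cite{GZ89,GZ00}, who recognized the periodic KdV pencil as an infinite dimensional Kronecker block. Other results on the circle come from the spectral theory of a particular Lax operator. McKean and Trubowitz \cite{MT76} treat KdV, including the question of when the local flows span the tangent spaces of its tori. See also \cite{KP03} for KdV, \cite{GK14} for defocusing NLS, \cite{CM99} for the Camassa-Holm equation, and \cite{McK81} for the Boussinesq equation near zero. Action-angle variables for the Gelfand-Dickey flows on the line are given in \cite{BS}. Completeness among local functionals is proved for the dispersionless hierarchies of semisimple Frobenius manifolds in \cite[\S3.6.5]{DZ01}. We know of no earlier theorem on the circle for a general class of pencils, or for large data in arbitrary rank.

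Some of these works construct action-angle coordinates, and we do not. We also do not treat pencils whose corank jumps at $z=\infty$ for all fields. Genericity cannot be omitted from \eqref{eq:complete}: for KdV at a constant field one has $\Pi=0$.

Sections \ref{sec:2}--\ref{sec:6} contain the general theory. The Drinfeld-Sokolov hierarchies are treated in Section \ref{sec:7}. In Section \ref{sec:8} we consider the non-local pencils of NLS and Krichever-Novikov type from \cite{DSK13}.

\section{Non-local Poisson pencils on the circle}\label{sec:2}

\subsection{Pencils with a common denominator}

Let $\mc O$ be a connected open set in the space of complex jets $(u,u',\dots,u^{(N)})$. Let $\mc V$ be the algebra of functions holomorphic on $\mc O$ and polynomial in the higher derivatives. A \emph{field} is a smooth map $u:\mb R\to\mb C^\ell$ whose $N$-jet stays in $\mc O$.

By a \emph{pencil} we mean a pair $H,K$ of compatible non-local Poisson structures over the field of fractions of $\mc V$, in the sense of \cite{DSK13}, together with decompositions
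$$
H=AB^{-1}\,,\qquad K=CB^{-1}\,.
$$
Here $A,B,C$ are $\ell\times\ell$ matrix differential operators over $\mc V$, and $B$ is non-degenerate. A common denominator exists by the Ore condition. For local structures one takes $B=1$. We put
$$
T_z=A+zC\,,
$$
so that \eqref{eq:ode} stands for $\xi=BF$, $T_zF=0$.

Evaluate all coefficients at a field $u$, and write $T=T_z$. For an operator $L$, denote by $\delta_PL$ the derivative of $L(u+tP)$ at $t=0$. Define the bidifferential expression $\Gamma(F,\eta)$ by
\begin{equation}\label{eq:Gamma}
\int P\cdot\Gamma(F,\eta)\,dx=\int\eta\cdot(\delta_PT)F\,dx
\quad\text{for all compactly supported }P\,.
\end{equation}
We use only two consequences of the axioms. Skewadjointness gives
\begin{equation}\label{eq:skew}
B^*T+T^*B=0\,.
\end{equation}
The Jacobi identity gives, for all smooth functions $F,g$ of $x$ such that $Tg=0$,
\begin{equation}\label{eq:jac}
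T^*\big((\delta_{TF}B)g+\Gamma(F,Bg)\big)+B^*(\delta_{TF}T)g=0\,.
\end{equation}
Indeed, by \cite[Prop.\,6.11]{DSK13} the Jacobi identity for $TB^{-1}$ is equivalent to the polynomial identity in $\lambda,\mu$ of \cite[Prop.\,6.9(iii)]{DSK13}. In that identity, let $\lambda$ and $\mu$ act as $\partial$ on $F$ and $g$ respectively, and drop the terms containing $Tg$. The result is \eqref{eq:jac}.

\subsection{Elliptic pencils}

We assume throughout that there are integers $p_i$, $q_j$ and $m\geq1$ such that
\begin{equation}\label{eq:orders}
\ord C_{ij}\leq p_i+q_j\,,\qquad \ord A_{ij}\leq p_i+q_j+m\,,
\end{equation}
where a negative bound means that the entry is zero. Let $c_{ij}$ be the coefficient of $\partial^{p_i+q_j}$ in $C_{ij}$, and $a_{ij}$ that of $\partial^{p_i+q_j+m}$ in $A_{ij}$. We assume that the matrices $a$ and $c$ are invertible at all jets of fields. The \emph{separant} is $r=ac^{-1}$. After shifting the weights we may suppose that $p_i\leq0<q_j$. We put
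$$
\deg C=\sum_i(p_i+q_i)\,,\qquad \deg T_z=\deg T_z^*=\deg C+m\ell\,.
$$

\begin{lemma}\label{lem:ode}
Let $L$ be one of the operators $C,T_z,T_z^*$, evaluated at a field. A solution of $LF=0$ on an interval extends uniquely to $\mb R$, and the solutions form a space of dimension $\deg L$. For compactly supported $P$, the equation $LF=P$ has a unique solution vanishing near $-\infty$.
\end{lemma}

\begin{proof}
We treat $C$; the other cases differ only in the weights and the leading matrix. Differentiate the $i$-th equation of $CF=P$ exactly $-p_i$ times. Put $Y=(F_j^{(n)})_{n<q_j}$ and $\hat P=(P_i^{(-p_i)})_i$. We get
\begin{equation}\label{eq:first}
\big(F_j^{(q_j)}\big)_j=c^{-1}\hat P+(\text{a linear function of }Y)\,,
\end{equation}
which is a first order system for $Y$. Its solution satisfies $CF=P$ if and only if $\partial^{-p_i-n}(CF-P)_i$ vanishes at one point $x_0$, for all $i$ and $1\leq n\leq-p_i$. These are linear conditions on $Y(x_0)$, with leading terms $\sum_jc_{ij}F_j^{(q_j-n)}$. They are triangular with respect to $n$, and the rows of $c$ are independent. Hence the conditions are independent, and all assertions follow.
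\end{proof}

We call $Y(x_0)$ the \emph{Cauchy data}. The proof shows that solutions depend continuously on the field, and holomorphically on $z$ and on holomorphic parameters in the field.

Let $S^1=\mb R/\mb Z$, and let $\mb F$ be $\mb R$ or $\mb C$. The \emph{phase space} $\mc M$ is an open subset of $C^\infty(S^1,\mb F^\ell)$ consisting of fields. It is a Baire space.

\begin{definition}\label{def:ell}
A ray in $\mb C$ issuing from $0$ is \emph{free} at $u\in\mc M$ if it contains no eigenvalue of $-(i\lambda)^mr(x)$, for $x\in S^1$ and $\lambda\in\mb R\setminus\{0\}$. The pencil is \emph{elliptic} at $u$ if finitely many free rays cut the plane into sectors of opening less than $m\pi$.
\end{definition}

If $r$ is constant or has real spectrum, all but finitely many rays are free, and the pencil is elliptic.

\subsection{Kernels and Lenard-Magri sequences}\label{sec:2.3}

Let $E=C^\infty(S^1,\mb C^\ell)$, with the bilinear pairing $(\xi|P)=\int_{S^1}\xi\cdot P\,dx$. Closures and orthogonal complements are taken in $E$, unless stated otherwise. If a functional $\varphi$ has gradient $BF_\varphi$ with $F_\varphi\in E$, its Hamiltonian vector fields are $AF_\varphi$ and $CF_\varphi$. The two brackets are
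$$
\{\varphi,\psi\}_H=(BF_\psi|AF_\varphi)\,,\qquad
\{\varphi,\psi\}_K=(BF_\psi|CF_\varphi)\,.
$$
By \eqref{eq:skew} they are skewsymmetric and do not depend on the choice of $F_\varphi,F_\psi$.

Fix $u\in\mc M$. Let $N_z$, $N_z^*$ and $N_\infty$ be the kernels in $E$ of $T_z$, $T_z^*$ and $C$. By \eqref{eq:skew}, $BN_z\subset N_z^*$. The \emph{set of jumps} is
$$
\Sigma(u)=\big\{z\in\mb C\ \big|\ \dim N_z>\min_{w\in\mb C}\dim N_w\big\}\,.
$$
We define
\begin{equation}\label{eq:XiPi}
\Xi=\overline{\sum_{z\notin\Sigma(u)}N_z^*}\,,\qquad
\Pi=\overline{\sum_{z\notin\Sigma(u)}CN_z}\,.
\end{equation}

A \emph{Lenard-Magri sequence} at $u$ is a sequence $F_0,F_1,\ldots\in E$ such that
$$
CF_0=0\,,\qquad CF_{n+1}=AF_n\,.
$$
It gives the solution $\xi_n=BF_n$, $P_n=CF_n$ of \eqref{eq:LM}. We denote by $\Xi_L$ and $\Pi_L$ the closed spans of all the $\xi_n$ and all the $P_n$ obtained in this way.

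\begin{remark}\label{rem:local}
The series $\sum F_n(-z)^{-n}$ solves $T_zF=0$. The solutions in $E((z^{-1}))$ form a vector space over $\mb C((z^{-1}))$. Its dimension is at most $\dim N_\infty$, since their leading coefficients lie in $N_\infty$. Hence any $\dim N_\infty$ sequences with independent generating series already span $\Xi_L$ and $\Pi_L$. If such sequences exist in $\mc V^\ell$, then $\Xi_L$ and $\Pi_L$ are the closed spans of the values at $u$ of the local gradients and flows of the hierarchy.
\end{remark}

\section{A criterion of completeness}\label{sec:3}

In this section $u\in\mc M$ is fixed, the pencil is elliptic at $u$, and $d=\dim N_\infty$.

\subsection{The recursion operator}\label{sec:3.1}

For $s\in\mb Z$ put $X^s=\bigoplus_jH^{s+q_j}(S^1)$ and $Y^s=\bigoplus_iH^{s-p_i}(S^1)$. The diagonal operators $\Lambda_X=((\partial+1)^{s+q_j})$ and $\Lambda_Y=((\partial+1)^{s-p_i})$ identify these spaces with $L^2$. By \eqref{eq:orders},
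\begin{equation}\label{eq:symbols}
\Lambda_YC\Lambda_X^{-1}=c+(\text{order}\leq-1)\,,\qquad
\Lambda_YA\Lambda_X^{-1}=a\partial^m+(\text{order}\leq m-1)\,.
\end{equation}
Thus $C:X^s\to Y^s$ and $T_z:X^{s+m}\to Y^s$ are Fredholm of index $0$, with smooth kernels and cokernels. In particular $\dim N_z^*=\dim N_z$.

Choose an isomorphism $k:\mb C^d\to N_\infty$. Let $\rho:E\to\mb C^d$ be the pairing with a basis of the periodic kernel of $C^*$. Choose $\iota:\mb C^d\to E$ with $\rho\iota=1$, and $\pi:E\to\mb C^d$, given by pairing with smooth functions, with $\pi k=1$. There is a unique operator $G$, bounded from $Y^s$ to $X^s$ for all $s$, such that
$$
CG=1-\iota\rho\,,\qquad \pi G=0\,,\qquad GC=1-k\pi\,.
$$
Put
$$
R=AG\,,\qquad b=Ak:\ \mb C^d\to E\,.
$$
The map $F\mapsto(y,\alpha)=(CF,\pi F)$ is a bijection onto $\Ker\rho\times\mb C^d$, and
\begin{equation}\label{eq:TR}
F=Gy+k\alpha\,,\qquad T_zF=(R+z)y+b\alpha\,.
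\end{equation}

\begin{lemma}\label{lem:res}
Consider $R$ as an operator in $Y^s$ with domain $Y^{s+m}$.
\begin{enumerate}[(a)]
\item As $z\to\infty$ along a free ray, $\|(R+z)^{-1}\|=O(|z|^{-1})$, and $z(R+z)^{-1}\to1$ strongly.
\item The set $\Omega$ of those $z$ for which $R+z$ is invertible has discrete complement and does not depend on $s$. The Riesz projection $Q_z$ of $R$ at $-z$ has finite rank and smooth image, and does not depend on $s$.
\item There is an entire function $\Delta\neq0$ such that $\Delta(z)(R+z)^{-1}$ is entire, and both functions are bounded by $\exp\big(\mathrm{const}\,(1+|z|)^{1/m}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:symbols}, $\Lambda_XG\Lambda_Y^{-1}-c^{-1}$ gains one derivative. Hence $\Lambda_YR\Lambda_Y^{-1}=r\partial^m+R_1$, where $R_1:H^{m-1}\to L^2$ is bounded. On a free ray the differential operator $r\partial^m+z$ is elliptic with parameter. Therefore \cite{Ag62,AV64} it is invertible for large $z$, and its inverse has norm $O(|z|^{-1+j/m})$ from $L^2$ to $H^j$, for $0\leq j\leq m$. The case $j=m-1$ allows us to absorb $R_1$ by a Neumann series, which gives the estimate in (a). The strong convergence follows from this estimate and from the identity $z(R+z)^{-1}v=v-(R+z)^{-1}Rv$ for smooth $v$. The resolvent is compact, and elliptic regularity gives (b).

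For (c), take $z_1\in\Omega$, and put $R_0=(R+z_1)^{-1}$, $w=z-z_1$. Then
$$
(R+z)^{-1}=R_0(1-wR_0)(1-w^2R_0^2)^{-1}\,.
$$
Since $R_0^2$ maps $Y^s$ to $Y^{s+2m}$, its singular values satisfy $s_n=O(n^{-2m})$. Let $\Delta(z)=\det(1-w^2R_0^2)$. By \cite[Ch.\,V, Thm.\,5.1]{GK69}, both $\Delta(z)$ and $\Delta(z)(1-w^2R_0^2)^{-1}$ are bounded by $\prod_n(1+|w|^2s_n)$. This product is at most $\exp(\mathrm{const}\,|w|^{1/m})$.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:crit}
Suppose that the pencil is elliptic at $u$ and that
\begin{equation}\label{eq:infty}
\dim N_\infty=\min_{z\in\mb C}\dim N_z\,.
\end{equation}
Then $\Sigma(u)$ is discrete, and $\Pi\subset\Xi^\perp$. Moreover:
\begin{enumerate}[(a)]
\item $\Xi^\perp/\Pi$ is finite dimensional if and only if $\Sigma(u)$ is finite;
\item $\Xi^\perp=\Pi$ if and only if $\Sigma(u)=\emptyset$, and in this case also $\Pi^\perp=\Xi$.
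\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the points of $\Omega$.} Let $z\in\Omega$. By \eqref{eq:TR}, $N_z$ is isomorphic to the kernel of the $d\times d$ matrix $\rho(R+z)^{-1}b$. Thus, without using \eqref{eq:infty}, we have
\begin{equation}\label{eq:upper}
\dim N_z\leq\dim N_\infty\qquad(z\in\Omega)\,.
\end{equation}
By \eqref{eq:infty} equality holds. So $\Sigma(u)$ does not meet $\Omega$, and
\begin{equation}\label{eq:transfer}
\rho(R+z)^{-1}b=0\,,\qquad
N_z=\big(k-G(R+z)^{-1}b\big)\mb C^d\,,\qquad
CN_z=(R+z)^{-1}b\,\mb C^d\,.
\end{equation}
The $d$ components of $\rho(R+z)^{-1}$ are independent, and by \eqref{eq:TR} they annihilate the image of $T_z$. Hence they form a basis of $N_z^*$.

For the moment, let the sums in \eqref{eq:XiPi} run over $\Omega$ only. We shall see in Step 2 that this changes nothing. The annihilator of $\Xi$ in $Y^s$ is
$$
\Xi_s^\perp=\big\{y\in Y^s\ \big|\ \rho(R+w)^{-1}y=0\ \text{ for all }w\in\Omega\big\}\,.
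$$
By the resolvent identity, $\Xi_s^\perp$ and $\Pi$ are invariant under the resolvent of $R$, and \eqref{eq:transfer} gives $\Pi\subset\Xi^\perp$. Both spaces are then invariant under the Laurent coefficients of the resolvent at any point $z$. These include $Q_z$ and the inverse of $R+z$ on $\Ker Q_z$. Letting $w\to\infty$ along a free ray, we also find that $\Xi_s^\perp\subset\Ker\rho$ and $b\,\mb C^d\subset\Pi$. Consequently $R\Pi\subset\Pi$.

\emph{Step 2: an arbitrary point $z$.} Let $F\in N_z$ correspond to $(y,\alpha)$. For $w\in\Omega$ we have
$$
y=(w-z)(R+w)^{-1}y-(R+w)^{-1}b\alpha\,.
$$
Applying $\rho$, we see that $y\in\Xi^\perp$. Since $\Xi^\perp\subset\Ker\rho$, it follows that
$$
N_z\simeq\big\{(y,\alpha)\in\Xi^\perp\times\mb C^d\ \big|\ (R+z)y+b\alpha=0\big\}\,.
$$
Write $Q=Q_z$. The component of this equation in $\Ker Q$ determines $(1-Q)y$ in terms of $\alpha$, and shows that $(1-Q)y\in\Pi$. Hence $N_z$ is isomorphic to the kernel of the following map of finite dimensional spaces:
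$$
\Phi:\ Q\Xi^\perp\oplus\mb C^d\to Q\Xi^\perp\,,\qquad \Phi(y,\alpha)=(R+z)y+Qb\alpha\,.
$$
Therefore $\dim N_z=d+\dim\Coker\Phi$. The operator $R+z$ is nilpotent on $Q\Xi^\perp$. So $\Phi$ is surjective if and only if $Q\Xi^\perp=\sum_{j\geq0}(R+z)^jQb\,\mb C^d$. By \eqref{eq:transfer}, this sum is $Q\Pi$. We have proved that
\begin{equation}\label{eq:jump}
z\notin\Sigma(u)\quad\Longleftrightarrow\quad Q_z\Xi^\perp=Q_z\Pi\,.
\end{equation}

Let $z\notin\Sigma(u)$. For $F\in N_z$, both $Qy$ and $(1-Q)y$ lie in $\Pi$, so $CN_z\subset\Pi$. Note that $Q\Xi_s^\perp=Q\Xi^\perp$, because $Q$ has smooth image. Since $\Phi$ is surjective, every element of $\Xi_s^\perp$ has the form $(R+z)y+b\alpha$ with $y\in\Xi^\perp_{s+m}$. By \eqref{eq:TR}, it lies in the image of $T_z$. Thus every distribution annihilating $\Xi$ annihilates $N_z^*$, and $N_z^*\subset\Xi$ by the Hahn-Banach theorem. So $\Xi$ and $\Pi$ are indeed the spaces \eqref{eq:XiPi}.

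\emph{Step 3: $\sum_zQ_z\Xi^\perp$ is dense in $\Xi_s^\perp$.} Let $\xi$ be a continuous functional on $Y^s$ which annihilates all $Q_z\Xi^\perp$, and let $P\in\Xi_s^\perp$. Put
$$
\phi(w)=\big(\xi\,\big|\,(R+w)^{-1}P\big)\,.
$$
The principal part of $\phi$ at $z$ is $(\xi|Q_z(R+w)^{-1}P)=0$, so $\phi$ is entire. By Lemma \ref{lem:res}(c) it is a quotient of two entire functions of order at most $1/m$. Hence its own order is at most $1/m$. It tends to zero along the free rays, and these bound sectors of opening less than $m\pi$. By the Phragm\'en-Lindel\"of theorem $\phi$ is bounded, and therefore $\phi=0$. Then $(\xi|P)=\lim w\phi(w)=0$, which proves the claim.

By \eqref{eq:jump}, it follows that $\Pi+\sum_{z\in\Sigma(u)}Q_z\Xi^\perp$ is dense in $\Xi^\perp_s$ for every $s$, and hence in $\Xi^\perp$. The $Q_z$ induce mutually orthogonal idempotents of finite rank on $\Xi^\perp/\Pi$, and the non-zero ones are those with $z\in\Sigma(u)$. This gives (a) and the equivalence in (b). Finally, if $\Sigma(u)=\emptyset$, then $\Pi$ is dense in every $\Xi_s^\perp$. An element of $\Pi^\perp$ is then annihilated by all distributions which annihilate $\Xi$, so it lies in $\Xi$.
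\end{proof}

\begin{example}
For $H=\partial^3$ and $K=\partial$ we have $\Sigma(u)=\{4\pi^2n^2\mid n\geq1\}$ for every $u$. So the absence of jumps at a generic field requires some nonlinearity of the pencil. The next section provides a suitable condition.
\end{example}

\section{The Lie algebra of a pencil}\label{sec:4}

\subsection{Solutions on the line}

Let $u$ be a field, not necessarily periodic, and let $T=T_z$. Denote by $V=V(z,u)$ and $V^\dagger$ the spaces of solutions on $\mb R$ of $Tf=0$ and $T^*\zeta=0$. By \eqref{eq:skew}, $BV\subset V^\dagger$. We call the pair $(z,u)$ \emph{reduced} if $B$ is injective on $V$. In that case $B:V\to V^\dagger$ is bijective, by Lemma \ref{lem:ode}. If $B=1$, all pairs are reduced.

Let $\chi$ be a smooth function equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Put
$$
\langle\zeta,f\rangle=\int\zeta\cdot T(\chi f)\,dx\,,\qquad \zeta\in V^\dagger,\ f\in V\,.
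$$
This is the boundary term in Lagrange's identity for $T$, so it does not depend on $\chi$. The same identity shows that
\begin{equation}\label{eq:lagr}
\int f\cdot T^*\theta\,dx=-\langle\zeta,f\rangle
\quad\text{if $\theta=0$ near $-\infty$ and $\theta=\zeta$ near $+\infty$}\,.
\end{equation}
For compactly supported $P$, the solution of $TF=P$ which vanishes near $-\infty$ coincides near $+\infty$ with an element $y_P\in V$. We have
\begin{equation}\label{eq:yP}
\langle\zeta,y_P\rangle=\int\zeta\cdot P\,dx\,,\qquad y_{T(\chi f)}=f\,.
\end{equation}
The first formula shows that the pairing is non-degenerate. The second shows that the $y_P$ fill $V$, even if $P$ is required to have support in a prescribed interval.

For small $t$, the fields $u$ and $u+tP$ agree near $\pm\infty$. Given $f\in V$, take the solution for $u+tP$ which equals $f$ near $-\infty$. Near $+\infty$ it equals an element of $V$, which we denote by $U_tf$.

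\begin{proposition}\label{prop:lie}
Let $(z,u)$ be reduced. The formulas
$$
B[f,g]=\Gamma(f,Bg)\,,\qquad \beta(f,g)=\langle Bf,g\rangle
$$
define a Lie bracket on $V$ and a non-degenerate invariant symmetric form. The maps $U_t$ are automorphisms of this Lie algebra, and
\begin{equation}\label{eq:var}
\frac{d}{dt}U_t\Big|_{t=0}=-\ad y_P\,.
\end{equation}
\end{proposition}

\begin{proof}
Equation \eqref{eq:jac} with $F=f$ shows that $\Gamma(f,Bg)\in V^\dagger$, so the bracket is defined. Differentiate \eqref{eq:skew} in a compactly supported direction $P$, and pair the result with $f$ and $g$. We get $\int Bg\cdot(\delta_PT)f+\int Bf\cdot(\delta_PT)g=0$, so the bracket is skewsymmetric.

Let $\chi_1,\chi_2$ be two functions like $\chi$, with the support of $\chi_1'$ to the left of that of $\chi_2'$. Put $F_1=\chi_1g$ and $F_2=(1-\chi_2)f$. Their supports have compact intersection, so \eqref{eq:skew} gives
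$$
0=\int BF_2\cdot TF_1+\int BF_1\cdot TF_2=\beta(f,g)-\beta(g,f)\,.
$$

Next apply \eqref{eq:jac} to $F=\chi f$. With $P=T(\chi f)$, it reads
$$
T^*\theta=-B^*(\delta_PT)g\,,\qquad \theta=(\delta_PB)g+\Gamma(\chi f,Bg)\,.
$$
The function $\theta$ vanishes near $-\infty$ and equals $B[f,g]$ near $+\infty$. Pair this equation with $h\in V$. By \eqref{eq:lagr}, \eqref{eq:Gamma} and \eqref{eq:yP},
$$
\beta([f,g],h)=\int Bh\cdot(\delta_PT)g=\int P\cdot B[g,h]=\beta([g,h],f)\,.
$$
Thus $\beta$ is invariant.

The operations $B$ and $\Gamma$ are local, and solutions are determined by their restrictions to a half-line. Hence $(z,u+tP)$ is reduced, and $U_t$ preserves the bracket. The $t$-derivative at $t=0$ of the perturbed solution vanishes near $-\infty$ and solves $T\dot F=-(\delta_PT)f$. Therefore
$$
\beta(g,\dot U_0f)=-\int Bg\cdot(\delta_PT)f=-\beta([f,g],y_P)=-\beta(g,[y_P,f])\,.
$$
This is \eqref{eq:var}. Since $\dot U_0$ is a derivation and the $y_P$ fill $V$, the Jacobi identity follows.
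\end{proof}

\subsection{Semisimple pencils}

For $u\in\mc M$, let $M(z,u)$ be the shift $f(x)\mapsto f(x+1)$ on $V(z,u)$. Its fixed space is $N_z$. If $(z,u)$ is reduced, it is an automorphism of the Lie algebra $V(z,u)$. We write $\Int V$ for the group of inner automorphisms of $V$.

\begin{definition}\label{def:ss}
Let $\mc M$ be connected. The pencil is \emph{semisimple} on $\mc M$, of rank $d$, if there is a reduced pair $(z,u)\in\mb C\times\mc M$ such that $V(z,u)$ is a semisimple Lie algebra of rank $d$, $M(z,u)\in\Int V(z,u)$, and $\dim N_\infty(u)\leq d$.
\end{definition}

The last inequality is automatic if $\deg C=d$.

\begin{lemma}\label{lem:ss}
Let the pencil be elliptic and semisimple of rank $d$ on $\mc M$.
\begin{enumerate}[(a)]
\item There is a finite set $Z\subset\mb C$ such that, for all $z\notin Z$ and all $u\in\mc M$, the pair $(z,u)$ is reduced, $V(z,u)$ is semisimple of rank $d$, and $M(z,u)$ is inner.
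\item On an open dense subset $\mc M'\subset\mc M$, both sides of \eqref{eq:infty} are equal to $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Z(u)$ be the set of $z$ for which $(z,u)$ is not reduced or $V(z,u)$ is not semisimple. If $\tilde u$ is close to $u$, a cutoff gives a field equal to $u$ near $-\infty$ and to $\tilde u$ near $+\infty$. Its solutions identify the spaces $V$ and $V^\dagger$ for $u$ with those for $\tilde u$, compatibly with $B$ and $\Gamma$. Hence $Z=Z(u)$ does not depend on $u$.

Fix $u$ and pass to Cauchy data at one point. The spaces $V$ and $V^\dagger$ become algebraic vector bundles over the $z$-line, and $B$ and $\Gamma$ depend polynomially on $z$. So $Z$ is Zariski closed. It is not all of $\mb C$, hence it is finite. Semisimple Lie algebras are rigid, so the $V(z,u)$ form a locally trivial family over the connected set $(\mb C\setminus Z)\times\mc M$. Therefore the rank is constant, and the monodromy is inner everywhere on this set.

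(b) The set $\mc M'=\{u\mid\dim N_\infty(u)\leq d\}$ is open and non-empty. On any segment in $\mc M$ its complement is given by analytic equations. So $\mc M'$ is dense in each convex open subset of $\mc M$ which it meets, and by connectedness it is dense in $\mc M$. An inner automorphism has at least $d$ independent fixed vectors. Thus $\dim N_z\geq d$ for $z\notin Z$, and by semicontinuity for all $z$. Now (b) follows from \eqref{eq:upper}.
\end{proof}

\section{Completeness of the Floquet integrals}\label{sec:5}

We consider the functionals $I_{n,z}(u)=\tr M(z,u)^n$, for $n\geq1$ and $z\notin Z$. The next result, together with Theorem \ref{thm:crit}, gives Theorem \ref{thm:main}(a).

\begin{theorem}\label{thm:floquet}
Let the pencil be elliptic and semisimple on $\mc M$.
\begin{enumerate}[(a)]
\item The gradient of $I_{n,z}$ is $BF$ for a unique $F\in N_z$. The functionals $I_{n,z}$ are in involution with respect to $H$ and $K$.
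\item For $u$ in an open dense set, the gradients $BF$ span a dense subspace of $\Xi$, and the vector fields $CF$ span a dense subspace of $\Pi$.
\item For generic $u$ we have $\Sigma(u)\subset Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P$ have support in $(x_0,x_0+1)$, and let $\tilde P$ be its periodic extension. Identify $V(z,u+t\tilde P)$ with $V=V(z,u)$ by taking germs at $x_0$. Then $M(z,u+t\tilde P)=M\,U_t$, where $M=M(z,u)$. By \eqref{eq:var},
\begin{equation}\label{eq:dM}
\frac{d}{dt}M(z,u+t\tilde P)\Big|_{t=0}=-M\ad y_P\,.
\end{equation}

(a) Define $\zeta\in V^\dagger$ by $\langle\zeta,f\rangle=-n\tr(M^n\ad f)$. This linear function of $f$ is invariant under $M$, so $\zeta$ is periodic. By \eqref{eq:dM} and \eqref{eq:yP}, the derivative of $I_{n,z}$ along $\tilde P$ is $(\zeta|\tilde P)$. Since $\zeta$ does not depend on $x_0$, a partition of unity shows that it is the gradient of $I_{n,z}$. As $(z,u)$ is reduced, $\zeta=BF$ for a unique $F\in N_z$, and $F$ depends continuously on $(z,u)$.

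Let $u\in\mc M'$. For $z\notin\Sigma(u)$ we have $BF\in\Xi$ and $CF\in\Pi$. Since $\Sigma(u)$ is discrete, this holds for all $z\notin Z$ by continuity. Also $AF=-zCF$. Now $\Pi\subset\Xi^\perp$ gives the involution on $\mc M'$, and by continuity on $\mc M$.

For (b) and (c), fix $u\in\mc M$ and a compact set $D\subset\mb C\setminus Z$. By \eqref{eq:yP} and compactness, there are real functions $P_1,\dots,P_\nu$ with support in $(0,1)$ such that the $y_{P_i}$ span $V(z,u)$ for every $z\in D$. Put $u_t=u+\sum t_i\tilde P_i$. By \eqref{eq:dM}, there are a neighborhood $D'$ of $D$ and a ball $\mc B\subset\mb C^\nu$ around $0$ such that
\begin{equation}\label{eq:sub}
\mc B\to\Int V(z,u)\,,\qquad t\mapsto M(z,u_t)\,,
\end{equation}
is a holomorphic submersion for each $z\in D'$.

(b) Take $D=\{z_*\}$. The map $g\mapsto(\tr g^n)_{n\leq\dim V}$ has finite fibers on a maximal torus of $\Int V$. So its differential has rank at least $d$ on a dense Zariski open subset of $\Int V$. Since \eqref{eq:sub} is a submersion, the gradients of the $I_{n,z_*}$ at $u_t$ span a space of dimension at least $d$ for some arbitrarily small real $t$. This property therefore holds on an open dense subset of $\mc M'$. At a point of this subset it persists for $z$ near $z_*$, so the gradients span $N_z^*=BN_z$ for all $z$ in a non-empty open subset of $\Omega$. The bases of $N^*_z$ and $N_z$ found in Step 1 of the proof of Theorem \ref{thm:crit} are holomorphic on the connected set $\Omega$. By the identity theorem and the Hahn-Banach theorem, any non-empty open subset of $\Omega$ gives the same closed spans $\Xi$ and $\Pi$.

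(c) The set of $u\in\mc M'$ with $\Sigma(u)\cap D=\emptyset$ is open. It suffices to prove that it is dense, since $\mb C\setminus Z$ is a countable union of compact sets. Consider the analytic set
$$
\mc J=\big\{(z,t)\in D'\times\mc B\ \big|\ \dim\Ker(M(z,u_t)-1)>d\big\}\,.
$$
In a connected semisimple group, the elements whose centralizer has dimension greater than the rank form a closed subset of codimension $3$ \cite[Thm.\,1.3]{St65}. By \eqref{eq:sub}, each fiber of $\mc J$ over $z$ has dimension at most $\nu-3$. Hence $\dim\mc J\leq\nu-2$. Stratify $\mc J$ so that the projection to $\mc B$ has constant rank on each stratum. We see that the image of $\mc J$ is covered by countably many locally closed complex submanifolds of dimension less than $\nu$. Each of them meets $\mb R^\nu$ in a set of measure zero. So there are arbitrarily small real $t$ for which $u_t$ has no jump in $D$.
\end{proof}

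\section{Completeness of the Lenard-Magri integrals}\label{sec:6}

\subsection{Entire fields}

Let $u$ satisfy the assumptions of Theorem \ref{thm:crit}. We saw in its proof that $R^nb\,\mb C^d\subset\Pi\subset\Ker\rho$. Hence, for each $\alpha\in\mb C^d$,
$$
F_0=k\alpha\,,\qquad F_{n+1}=GR^nb\alpha
$$
is a Lenard-Magri sequence. By Remark \ref{rem:local},
\begin{equation}\label{eq:PiL}
\Pi_L=\overline{\sum_{n\geq0}R^nb\,\mb C^d}\ \subset\ \Pi\,,\qquad
\Xi_L=\overline{B(N_\infty+G\Pi_L)}\,.
\end{equation}

\begin{definition}\label{def:entire}
A field $u\in\mc M$ is \emph{entire} if the coefficients of $A$ and $C$, evaluated at $u$, extend to entire functions of $x$, and $c(x)$ is invertible for all $x\in\mb C$.
\end{definition}

If $A$ and $C$ have polynomial coefficients and $c$ is constant, all trigonometric polynomials are entire fields.

\begin{lemma}\label{lem:gevrey}
Suppose in addition that $u$ is entire and $r$ is constant. For all $s\in\mb Z$, $\alpha\in\mb C^d$ and $\epsilon>0$ we have
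$$
\|R^nb\alpha\|_{Y^s}\leq\mathrm{const}\cdot(\epsilon n)^{mn}\,,\qquad n\geq1\,.
$$
\end{lemma}

\begin{proof}
For an entire periodic vector function $v$, let $|v|_\sigma$ be the maximum of $|v_i^{(j)}(x)|$ over all $i$, $0\leq j\leq-p_i$, and $|\mathrm{Im}\,x|\leq\sigma$. Fix $L>1$. Below, $\gamma_L$ denotes constants which may depend on $L$, but not on $v$ or on $\sigma\leq L$.

Let $v$ be entire and periodic, with $\rho v=0$. Then $F=Gv$ solves $CF=v$, and hence solves \eqref{eq:first} with $P=v$. This system has entire periodic coefficients, so $F$ is entire. On the real line the vector $Y$ is bounded by $\mathrm{const}\,|v|_0$, because $G:Y^0\to X^0$ is bounded. Gronwall's inequality on vertical segments gives $|Y(x)|\leq\gamma_L|v|_\sigma$ for $|\mathrm{Im}\,x|\leq\sigma$.

Now $Rv=AF$. Use \eqref{eq:first} to eliminate the derivatives $F_j^{(n)}$ with $n\geq q_j$. For $j\leq-p_i$, the function $(Rv)_i^{(j)}$ becomes a linear combination of the components of $Y,\hat v,\dots,\hat v^{(m-1)}$, with entire periodic coefficients, plus the term $(r\hat v^{(m)})_i$ when $j=-p_i$. Cauchy's inequalities give
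$$
|Rv|_{\sigma-h}\leq\big(\kappa h^{-m}+\gamma_Lh^{1-m}\big)|v|_\sigma\,,\qquad 0<h\leq\min(1,\sigma)\,.
$$
The constant $\kappa$ does not depend on $L$, because $r$ is constant.

The function $b\alpha$ is entire, since $Ck\alpha=0$, and all $R^jb\alpha$ lie in $\Ker\rho$. Apply the last inequality $n$ times, with $h=(L-1)/n$. For large $n$ we obtain
$$
|R^nb\alpha|_1\leq(2\kappa)^n\Big(\frac{n}{L-1}\Big)^{mn}|b\alpha|_L\,.
$$
The norm $|\cdot|_1$ dominates every Sobolev norm on $S^1$, and $L$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:entire}
Under the assumptions of Lemma \ref{lem:gevrey} we have $\Pi_L=\Pi$.
\end{proposition}

\begin{proof}
Let $\xi$ be a distribution annihilating $\Pi_L$, and put $\phi(z)=(\xi|(R+z)^{-1}b\alpha)$. We must show that $\phi=0$. Since $\xi$ annihilates all $R^jb\alpha$, for every $n$ we have
$$
\phi(z)=(-z)^{-n}\big(\xi\,\big|\,(R+z)^{-1}R^nb\alpha\big)\,.
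$$
For large $z$ on a free ray, Lemmas \ref{lem:res}(a) and \ref{lem:gevrey} bound this by $\mathrm{const}\,(\epsilon n|z|^{-1/m})^{mn}$. Take for $n$ the integer part of $|z|^{1/m}/(e\epsilon)$. Then
$$
|\phi(z)|\leq\mathrm{const}\cdot\exp\big(-m|z|^{1/m}/(e\epsilon)\big)\,,
$$
and $\epsilon>0$ is arbitrary. By Lemma \ref{lem:res}(c), $w\mapsto(\Delta\phi)(w^m)$ is an entire function of exponential type. Along a ray it decays faster than any exponential. The indicator of a non-zero function of exponential type is finite in every direction \cite{Le96}. Hence $\phi=0$.
\end{proof}

\subsection{Generic fields}

The following is Theorem \ref{thm:main}(b).

\begin{theorem}\label{thm:LM}
Let the pencil be semisimple on $\mc M$, with constant separant, and let the entire fields be dense in $\mc M$. Then $\Pi_L=\Pi$ and $\Xi_L=\Xi$ for generic $u\in\mc M$.
\end{theorem}

\begin{proof}
Since $\mc M$ has a countable base, it suffices to work in a small neighborhood $\mc U\subset\mc M'$ of a point $u_0\in\mc M'$. Keep $\iota$ and $\pi$ fixed. The dimension of $N_\infty$ is constant on $\mc U$. Hence $k$, $\rho$, $G$, $R$ and $b$ depend continuously on $u\in\mc U$, as operators between the Sobolev spaces. After shrinking $\mc U$, there is a point $z_*$ which lies in $\Omega$ for all $u\in\mc U$.

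For $s,j\geq1$, let $\mc U_{s,j}$ be the set of $u\in\mc U$ with the following property: each of the $d$ columns of $(R+z_*)^{-1}b$ has distance less than $1/j$ in $Y^s$ from the linear span of the columns of all $R^nb$. This set is open, since the property is witnessed by finitely many linear combinations with fixed coefficients. By Proposition \ref{prop:entire} it contains all entire fields of $\mc U$, so it is dense.

On the residual set $\bigcap\mc U_{s,j}$ we have $(R+z_*)^{-1}b\,\mb C^d\subset\Pi_L$. Dividing $R^n$ by $R+z_*$ with remainder, we see that $\Pi_L$ is invariant under $(R+z_*)^{-1}$. So it contains all Taylor coefficients of $(R+z)^{-1}b\alpha$ at $z_*$. As $\Omega$ is connected, $\Pi_L=\Pi$.

Finally, by \eqref{eq:transfer} and Lemma \ref{lem:res}(a), the closed span of the spaces $N_z$, $z\in\Omega\setminus Z$, is the closure of $N_\infty+G\Pi$. For these $z$ we have $N_z^*=BN_z$. Thus $\Xi=\overline{B(N_\infty+G\Pi)}$, which equals $\Xi_L$ by \eqref{eq:PiL}.
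\end{proof}

Completeness at generic points has a consequence at all points. By a \emph{first integral} of the hierarchy we mean a functional $\varphi$ on $\mc M$ whose gradient is $BF_\varphi$, with $F_\varphi:\mc M\to E$ continuous, and annihilates all Lenard-Magri vector fields.

\begin{corollary}\label{cor:comm}
Under the assumptions of Theorem \ref{thm:LM}, suppose that $\Sigma(u)\cap Z=\emptyset$ for generic $u$. Then $\Xi_L^\perp=\Pi_L$ and $\Pi_L^\perp=\Xi_L$ for generic $u$. Any two first integrals of the hierarchy are in involution on all of $\mc M$, with respect to both $H$ and $K$.
\end{corollary}

\begin{proof}
The first assertion combines Theorems \ref{thm:crit}, \ref{thm:floquet}(c) and \ref{thm:LM}. Let $\varphi,\psi$ be first integrals. At a generic point, $BF_\psi\in\Pi_L^\perp=\Xi_L$. For any Lenard-Magri sequence, \eqref{eq:skew} gives
$$
(BF_n|CF_\varphi)=-(BF_\varphi|CF_n)=0\,,\qquad
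(BF_n|AF_\varphi)=-(BF_\varphi|CF_{n+1})=0\,.
$$
So both brackets of $\varphi$ and $\psi$ vanish on a dense set. They are continuous, hence they vanish everywhere.
\end{proof}

\section{Drinfeld-Sokolov hierarchies}\label{sec:7}

Let $\mf g$ be a simple complex Lie algebra, with Killing form $\kappa$, Coxeter number $h$ and exponents $m_1,\dots,m_\ell$. Let $e,f$ be the nilpotent elements of a principal $\mf{sl}_2$-triple, and let $e_\theta$ be a highest root vector. Choose a basis $e_i$ of the centralizer $\mf g^e$, with $e_i$ of principal degree $m_i$. Put
$$
\nabla_z=\partial+\ad\Big(f+ze_\theta+\sum_iu_ie_i\Big)\,.
$$
We recall the following facts from \cite{DS85}; see also \cite{DSKV13}.
\begin{enumerate}[(i)]
\item For each covector $\xi$ there is a unique $\mf g$-valued function $X_\xi$ such that $\kappa(X_\xi,e_i)=\xi_i$ and $\nabla_zX_\xi\in\mf g^e$. It is a differential polynomial in $\xi$ and $u$. The Drinfeld-Sokolov pencil is local, and is given, up to signs, by $(H+zK)\xi=\nabla_zX_\xi$.
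\item The entry $(H+zK)_{ij}$ is homogeneous of weight $m_i+m_j+1$, if $\partial$, $u_i$ and $z$ have weights $1$, $m_i+1$ and $h$.
\item The equation $\nabla_zX=0$ has $\ell$ solutions in $\mf g((z^{-1}))$ with differential polynomial coefficients. They are obtained by conjugation from a basis of the centralizer of $f+ze_\theta$. Their pairings with the $e_i$ are the generating series of the gradients of the local Hamiltonians of the hierarchy.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:DS}]
We take $B=1$. By (i), the map $\xi\mapsto X_\xi$ identifies $V(z,u)$ with the space of solutions of $\nabla_zX=0$.

By (ii), the bounds \eqref{eq:orders} hold with $p_i=m_i$, $q_j=m_j+1-h$ and $m=h$, and the matrices $a,c$ are constant. Since $\sum m_i=\ell h/2$, we have $\sum(p_i+q_i)=\ell$. At $u=0$ the operator $H+zK$ has constant coefficients, and the determinant of its symbol is $\lambda^\ell\det(a\lambda^h+zc)$. By the identification of solutions, for each $z$ this is a non-zero multiple of $\det(\lambda+\ad(f+ze_\theta))$. The latter polynomial has degree $\dim\mf g=\ell+\ell h$, so $\det a\neq0$. For $z\neq0$ the element $f+ze_\theta$ is regular semisimple \cite{Kos59}. Hence the root $\lambda=0$ has multiplicity $\ell$, and $\det c\neq0$. The pencil is therefore elliptic, with constant separant and with $\deg C=\ell$.

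Let $\xi,\eta\in V$, and let $P$ be a compactly supported function with values in $\mf g^e$. Then
$$
\int\eta\cdot(\delta_PT_z)\xi
=\int\kappa\big(X_\eta,[P,X_\xi]+\nabla_z\delta_PX_\xi\big)
=\int\kappa\big(P,[X_\xi,X_\eta]\big)\,.
$$
So $\xi\mapsto X_\xi(0)$ is an isomorphism of Lie algebras $V(z,u)\simeq\mf g$, for all $z$ and $u$. The monodromy of $\nabla_z$ is inner. Thus the pencil is semisimple of rank $\ell$, and $Z=\emptyset$.

Trigonometric polynomials are entire fields, and they are dense. The solutions in (iii) are independent over $\mb C((z^{-1}))$ at every field. By Remark \ref{rem:local}, the local gradients and flows span $\Xi_L$ and $\Pi_L$. It remains to apply Corollary \ref{cor:comm}.
\end{proof}

\section{Pencils of rank one}\label{sec:8}

A three dimensional complex Lie algebra with a non-degenerate invariant symmetric form is either abelian or isomorphic to $\mf{sl}_2$, and all automorphisms of $\mf{sl}_2$ are inner. So Proposition \ref{prop:lie} gives the following test.

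\begin{lemma}\label{lem:one}
Suppose that $\deg C=1$ and $\deg T_z=3$. If the bracket on $V(z,u)$ is non-zero for one reduced pair, then the pencil is semisimple on the connected component of $u$.
\end{lemma}

\begin{example}
The Camassa-Holm pencil is $H=\partial^3-\partial$, $K=2u\partial+u'$. On positive fields it is elliptic, with non-constant separant $1/(2u)$. Its bracket is $[f,g]=z(f'g-fg')$, so $Z=\{0\}$. The space $N_0$ consists of the constants, so there is no jump at $0$. Hence the Floquet integrals are complete at a generic positive field; compare \cite{CM99}.
\end{example}

\subsection{NLS type systems}

Let the fields be $(u,v)$. Put $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $w=(v,-u)^t$. The pencil of \cite[Sec.\,10]{DSK13} is
$$
H=\partial+a_2J+a_3\,w\partial^{-1}\circ w^t\,,\qquad K=J+b_3\,w\partial^{-1}\circ w^t\,,
$$
with $(a_3,b_3)\neq(0,0)$. For $a_2=0$, $a_3=2\alpha$, $b_3=2\beta$ and $\psi=u+iv$, its hierarchy contains the equation
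$$
i\psi_t=\psi_{xx}+\alpha\psi|\psi|^2+i\beta(\psi|\psi|^2)_x\,.
$$

\begin{theorem}
Suppose that $b_3=0$ or $a_2-a_3/b_3\notin2\pi\mb Z$. Then the local gradients and flows of this hierarchy satisfy \eqref{eq:complete} at a generic real or complex periodic field. For the remaining values of the parameters, $\dim\Xi_L^\perp/\Pi_L<\infty$ at a generic field.
\end{theorem}

\begin{proof}
First let $\mc O=\{u\neq0\}$. The common denominator of \cite[Sec.\,10]{DSK13} is
$$
B=\begin{pmatrix}1&0\\ v/u&u^{-1}\partial\circ u\end{pmatrix}.
$$
Put $\xi=BF$ and $\theta=-uF_2$. This identifies the functions $F$ with the pairs $(\xi,\theta)$ such that $\theta'=w\cdot\xi$, and
$$
T_zF=\xi'+(a_2+z)J\xi+\gamma\theta w\,,\qquad \gamma=a_3+zb_3\,.
$$
The bounds \eqref{eq:orders} hold with $p=(0,0)$, $q=(0,1)$ and $m=1$. We have $\det c=1$ and $r=J^{-1}$. Thus $\deg C=1$ and $\deg T_z=3$.

If $\gamma\neq0$, the pair formed by $z$ and any field is reduced. For two solutions $(\xi,\theta)$ and $(\eta,\tau)$, integration by parts gives
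$$
\int\eta\cdot(\delta_PT_z)F=\gamma\int\delta_Pw\cdot(\theta\eta-\tau\xi)\,.
$$
So the bracket is non-zero, and Lemma \ref{lem:one} applies on every component of the phase space, with $Z=\{z\mid\gamma=0\}$. This set is empty if $b_3=0$. If $\gamma=0$ and $a_2+z\notin2\pi\mb Z$, a periodic solution has $\xi=0$ and constant $\theta$. So there is no jump at this point.

Next we check that the Lenard-Magri sequence is local. It starts with $F_0=(-b_3u,1/u)^t$. It is shown in \cite[Sec.\,10]{DSK13} that $CF=P$ has a solution in differential functions whenever $uP_1+vP_2$ is a total derivative. By \cite[Lem.\,7.2]{DSK13}, $AF_n$ is orthogonal in this sense to $BF_0,\dots,BF_n$. Now $BF_0=-b_3(u,v)^t$. If $b_3=0$, then $AF_0=a_3(-v,u)^t$ and $BF_1=a_3(u,v)^t$. In both cases the recursion can be continued indefinitely in differential functions, and it yields the hierarchy of \cite{DSK13}.

Both $H$ and $K$ are invariant under $SO(2,\mb C)$. We may therefore use the same denominator in rotated coordinates, with $\tilde u=\sqrt2\,u+iv$ in place of $u$. The condition that $\tilde u$ has no zeros is open and dense among the real fields, and also among the complex ones. Such a $\tilde u$ can be approximated by functions $\exp(2\pi inx+g)$, where $n\in\mb Z$ and $g$ is a trigonometric polynomial. In the real case this determines $u$ and $v$, and they are entire. In the complex case we also approximate the second coordinate by a trigonometric polynomial. So the entire fields are dense, and Theorem \ref{thm:main} and Remark \ref{rem:local} apply.
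\end{proof}

\subsection{KN type systems}

Put $S=\frac1{u'}\partial\circ\frac1{u'}$ and $D=\partial\circ\frac1{u'}\partial\circ\frac1{u'}\partial$. The pencil of \cite[Sec.\,9]{DSK13} is $H=S^{-1}+a_0D^{-1}$, $K=D^{-1}$, where $a_0$ is a constant. Its hierarchy contains the Schwarz KdV equation $u_t=u'''-\frac32(u'')^2/u'$. Let $\mc M$ be the set of complex periodic fields for which $u'$ and $D(u')$ have no zeros.

\begin{theorem}
For this pencil the Floquet integrals satisfy $\dim\Xi^\perp/\Pi<\infty$ at a generic point of $\mc M$.
\end{theorem}

\begin{proof}
Put $\gamma=a_0+z$. By \cite[Lem.\,9.1]{DSK13} we may take $C=D(u')^{-1}\partial$, $B=DC$, and
$$
T_z=\Big(\partial^2-2\frac{u''}{u'}\partial+\Big(\frac{u''}{u'}\Big)'+\gamma\Big)C-u'\,.
$$
So $m=2$, $r=1$, $\deg C=1$ and $\deg T_z=3$. The operator $T_z$ maps the basis of $\Ker B$ given in \cite[Lem.\,9.2]{DSK13} to the functions $-u',\gamma,\gamma u,\gamma u^2$. These are independent if $\gamma\neq0$, because $D$ annihilates $1,u,u^2$ but not $u'$. So all pairs with $\gamma\neq0$ are reduced.

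We have $ST_z=(D+\gamma S)C$. Let $\mc S=u'''/u'-\frac32(u''/u')^2$. Then $F\mapsto\varphi=CF/u'$ identifies $V(z,u)$ with the space of solutions of
$$
\varphi'''+(2\mc S+\gamma)\varphi'+\mc S'\varphi=0\,.
$$
This is the symmetric square of Hill's equation $y''+(\mc S/2+\gamma/4)y=0$. Suppose that the bracket vanished for all reduced pairs on some component of $\mc M$. By \eqref{eq:var}, $\tr M(z,u)$ would not depend on $u$ there. The asymptotics of Hill's discriminant as $z\to+\infty$ would then show that $\int\mc S\,dx$ is constant. But the gradient of this functional is $-D(u')\neq0$. Hence Lemma \ref{lem:one} and Theorem \ref{thm:main}(a) apply on every component.
\end{proof}

\end{document}
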